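\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{examples}[thm]{Examples}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\cok}{\operatorname{cok}}

\begin{document}

\title[Undecidability for labelled graphs]{Undecidability for labelled graphs, Markov chains and their $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether two finite mixing Markov chains with rational transition probabilities are conjugate, or whether two finite labelled graphs are conjugate, or flow equivalent. Along the way we show that shift equivalence and strong shift equivalence are undecidable for matrices of Laurent polynomials with nonnegative integer coefficients. Finally, we show that equivariant Morita equivalence is undecidable for the simple $C^*$-algebras of irreducible shifts of finite type, equipped with their natural torus actions.

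\vspace{3mm} \noindent{\sc keywords:} labelled graph, Markov chain, strong shift equivalence, flow equivalence, $C^*$-algebra, undecidability.

\vspace{3mm} \noindent{\sc MSC (2020):} 37B10, 46L55, 03D35, 19C20.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Our aim is to show that finite labelled graphs cannot be classified by an algorithm. A labelled graph $(E,\pi)$, in which $\pi$ assigns a letter of an alphabet $\mathcal A$ to each edge of $E$, can be read in three ways. It is a sliding block code from a shift of finite type onto a sofic shift. If the labels are probabilities, it is a Markov chain. If it is left-resolving, it determines the $C^*$-algebra of Bates and Pask \cite{bp}, on which the torus $\T^{\mathcal A}$ acts by rescaling each generator separately. Each reading has its own notion of equivalence, and we prove that all three are undecidable.

The problem of classifying Markov chains up to conjugacy, also called block isomorphism, goes back to Williams \cite{w}. It was reduced to strong shift equivalence of matrices over a group semiring in \cite{pw,pt}, and many invariants are known (see \cite{ptb,mt} amongst others). Hamachi and Nasu gave a similar reduction for labelled graphs \cite{hn}. Flow equivalence of labelled graphs was proposed for study in \cite{bp}, and underlies the work on sofic shifts in \cite{bce}.

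The published decision results for such problems are, as far as we know, all positive. Kim and Roush showed that shift equivalence is decidable for shifts of finite type and for sofic shifts \cite{kr1,kr2}. Flow equivalence of shifts of finite type and isomorphism of unital graph algebras are decidable \cite{bst,errs}, and one-sided Markov chains have an effective measure-theoretic classification \cite{amt}. We refer to \cite[\S 19]{boyle} for a discussion of open decision problems. Conjugacy of cellular automata is undecidable \cite{jk}, but there the code is iterated and can simulate a computation. No code is iterated in the problems considered here.

In section \ref{WG} we set up a common language for the three readings, that of graphs whose edges are weighted in an abelian group $G$. We describe moves on such graphs which give rise to conjugacies. As in \cite{bw}, time is treated as one of the weights.

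In section \ref{PM} we convert a Diophantine equation into a matrix over a quotient of a Laurent polynomial ring. The matrix is elementary if the equation has a solution, and otherwise does not lift to any invertible matrix. The conversion passes through a linear differential equation and a symbol in $K_2$. The use of the operators $x\,\partial/\partial x$ to encode Diophantine equations is borrowed from \cite{adler,dl}, and we also use a variant of Reiffen's example \cite{reiffen} of a nonconstant function with zero differential.

In section \ref{UT} we prove our main result, Theorem \ref{main}. It produces two weighted graphs which are strong shift equivalent if the equation has a solution, and otherwise are not even shift equivalent. Recording a double coset in the transitions between two blocks is an idea from \cite{kr3}, and placing an arbitrary matrix beneath a large Perron eigenvalue is in the spirit of \cite{bh}. The difficulty is that the graphs must be written down before we know how large a solution is.

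In section \ref{App} we draw three consequences. In section \ref{MC} we show that conjugacy of mixing Markov chains with rational transition probabilities is undecidable. In section \ref{LG} we do the same for conjugacy and for flow equivalence of labelled graphs. In section \ref{GA} we treat isomorphism of quasi-free actions on simple Cuntz-Krieger algebras, and equivariant Morita equivalence of the simple algebras which \cite{bp} attaches to irreducible sofic shifts.

We start by recalling the objects to be classified.

\section{Markov Chains and Labelled Graphs}

\noindent Our reference for symbolic dynamics is \cite{lm}. Graphs $E=(E^0,E^1,r,s)$ are finite and have no sinks, and $(\X_E,\sigma)$ denotes the two-sided edge shift. A {\em flow equivalence} between shift spaces is a homeomorphism between their suspensions which maps orbits to orbits and preserves their direction.

\subsection{Markov Chains}

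Let $E$ be irreducible, and let $P:E^1\to(0,1]$ satisfy $\sum_{s(e)=v}P(e)=1$ for all $v\in E^0$. These data define a Markov chain with state space $E^1$, which moves from $e$ to $e'$ with probability $P(e')$ when $r(e)=s(e')$. Its stationary law is a measure on $\X_E$, and is the unique equilibrium state of $x\mapsto\log P(x_0)$ (see \cite{ptb}). Two Markov chains are {\em conjugate} if some topological conjugacy of the shift spaces carries one measure to the other.

\subsection{Labelled Graphs}\label{lgdefs}

A labelling $\pi:E^1\to\mathcal A$ induces a factor map, also written $\pi$, from $\X_E$ onto a sofic shift $\X_{(E,\pi)}$. Labelled graphs $(E,\pi)$ and $(F,\pi')$ are {\em conjugate} if there are conjugacies $\psi:\X_E\to\X_F$ and $\phi:\X_{(E,\pi)}\to\X_{(F,\pi')}$ with $\pi'\psi=\phi\pi$. They are {\em flow equivalent} if the same holds on the suspensions, with $\psi$ and $\phi$ flow equivalences (see \cite{hn} and \cite[\S 2]{bce}).

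Let $Y\subseteq\mathcal A^{\Z}$ be an irreducible sofic shift with minimal left-resolving presentation $(E,\pi)$. We write $C^*(Y)$ for the algebra $C^*(E,\pi,\mathcal E^0)$ of \cite[\S 6.3]{bp}. By \cite[Proposition 3.3.16]{lm} and irreducibility, every vertex is the only source of some word, so $\mathcal E^0$ contains all singletons. Hence \cite[Theorem 6.6]{bp} gives an isomorphism
\begin{equation}\label{bpiso}
C^*(Y)\cong C^*(E),\qquad s_a\mapsto\sum_{\pi(e)=a}s_e .
\end{equation}
In particular $C^*(Y)$ is simple when $Y$ is infinite. The {\em full gauge action} of $\T^{\mathcal A}$ on $C^*(Y)$ fixes the generating projections and sends $s_a$ to $z_as_a$.

\section{Weighted graphs}\label{WG}

\noindent Let $G$ be a finitely generated free abelian group, written multiplicatively. We order $\Z G$ coefficientwise and write $\Z_+G$ for its positive cone.

A square matrix $A$ over $\Z_+G$ with no zero rows describes a graph $E_A$ with a {\em weight function} $c_A:E_A^1\to G$, the entry $A_{vw}$ being the sum of the weights of the edges from $v$ to $w$. We write $\X_A$ for the edge shift, and $c_A(x)=c_A(x_0)$ for $x\in\X_A$. The weight of a periodic orbit is the product of the values of $c_A$ at its points. Matrices act on row vectors. Thus $\cok(1-A)$ is the $\Z G$-module with a generator for each vertex and relations $v=\sum_wA_{vw}w$. The sum of the generators is called its {\em unit}.

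\begin{dfn}
A conjugacy $\phi:\X_A\to\X_B$ is {\em weighted} if there is a continuous $\beta:\X_A\to G$ such that
\begin{equation}\label{cohom}
c_B(\phi x)=c_A(x)\,\beta(\sigma x)\,\beta(x)^{-1}\quad\text{for all }x\in\X_A .
\end{equation}
{\em Strong shift equivalence} is the equivalence relation generated by $PQ\sim QP$, where $P,Q$ are rectangular matrices over $\Z_+G$. We call $A$ and $B$ {\em shift equivalent} if there are such $P,Q$ and $j\ge1$ with $AP=PB$, $QA=BQ$, $PQ=A^j$ and $QP=B^j$.
\end{dfn}

\noindent We need two classical facts. The first is the locally constant case of Liv\v{s}ic's theorem. The second is Parry's extension of Williams' theorem (see \cite{pw,pt} and \cite[Proposition 2.7.1]{bsu}).

\begin{thm}\label{classical}
Let $A$ and $B$ be irreducible.
\begin{itemize}
\item[(i)] A continuous map from $\X_A$ to a discrete abelian group whose product over every periodic orbit is trivial has the form $(\beta\circ\sigma)\beta^{-1}$ with $\beta$ continuous. So a conjugacy is weighted if and only if it preserves the weights of periodic orbits.
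\item[(ii)] There is a weighted conjugacy $\X_A\to\X_B$ if and only if $A$ and $B$ are strong shift equivalent.
\end{itemize}
\end{thm}

\noindent In (ii) we may assume that no factor in the chain has a zero row, by discarding the vertices which lie on no bi-infinite path.

\begin{dfn}
A {\em contraction} is the passage
\[
A=\begin{pmatrix}A_0&P\\Q&0\end{pmatrix}\longmapsto A'=A_0+PQ ,
\]
where $A$ is a matrix over $\Z_+G$ with no zero rows. It deletes the vertices of the second block, and turns each path of length two through one of them into an edge. It induces the isomorphism $(x,x')\mapsto x+x'Q$ from $\cok(1-A)$ to $\cok(1-A')$. Two matrices are {\em related} if they are joined by a chain of contractions and their inverses. They are {\em unitally related} if some such chain carries unit to unit.
\end{dfn}

\begin{examples}\label{moves}
(i) If $P$ and $Q$ have no zero rows then $PQ$ and $QP$ are related, since both are contractions of $\left(\begin{smallmatrix}0&P\\Q&0\end{smallmatrix}\right)$. The induced isomorphism is $x\mapsto xP$.

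(ii) If $A_1$ and $A_2$ are square and have no zero rows, then
\[
A=\begin{pmatrix}A_1&D\\Z&A_2\end{pmatrix}\quad\text{and}\quad A'=\begin{pmatrix}A_1&D\\ZA_1&A_2+ZD\end{pmatrix}
\]
are related. To see this, apply (i) to the factorisation
\[
A=\begin{pmatrix}A_1&D&0\\0&A_2&Z\end{pmatrix}\begin{pmatrix}1&0\\0&1\\1&0\end{pmatrix}
\]
and then contract the third block. The induced isomorphism sends $x$ to $xA'$, which equals $x$ in $\cok(1-A')$.
\end{examples}

\noindent From now on $G=\langle t\rangle\times G_0$, where $t$ plays the role of time. A matrix has {\em degree one} if all its weights lie in $tG_0$.

\begin{lem}\label{relconj}
If $A$ and $B$ have degree one and are related, then there is a weighted conjugacy $\X_A\to\X_B$.
\end{lem}

\begin{proof}
For an arbitrary $A$, let $\mathsf Z_A$ be the orbit space of the homeomorphism $(x,h)\mapsto(\sigma x,h\,c_A(x))$ of $\X_A\times G$. The group $G$ acts on $\mathsf Z_A$ by translation. Suppose that $A'$ is a contraction of $A$. The set of $(x,h)$ for which $s(x_0)$ is not deleted is open and $G$-invariant, and it meets every orbit. Its first return map is the corresponding homeomorphism of $\X_{A'}\times G$. Orbit maps are open, so we obtain a $G$-equivariant homeomorphism $\mathsf Z_{A'}\to\mathsf Z_A$.

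If $A$ has degree one, each orbit meets $\X_A\times G_0$ exactly once. Then $\mathsf Z_A=\X_A\times G_0$, and $t^{-1}$ acts by $(x,h)\mapsto(\sigma x,h\,t^{-1}c_A(x))$. A $G_0$-equivariant homeomorphism $\mathsf Z_A\to\mathsf Z_B$ has the form $(x,h)\mapsto(\phi x,h\beta(x))$. It commutes with $t^{-1}$ precisely when $\phi$ is a conjugacy and (\ref{cohom}) holds.
\end{proof}

\section{From polynomials to matrices}\label{PM}

\noindent By the negative solution of Hilbert's tenth problem \cite{mat}, there are $l,\delta\ge1$ such that no algorithm decides whether a polynomial $f\in\Z[\xi_1,\dots,\xi_l]$ of degree at most $\delta$ has a zero in $\Z^l$. We fix $l$ and $\delta$, and say that $f$ is {\em solvable} if it has such a zero. A subscript $\Q$ denotes tensor product with $\Q$, and $\operatorname{EL}_n$ denotes the group generated by the elementary $n\times n$ matrices. This section is devoted to the following result.

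\begin{prop}\label{algebra}
There are $d\ge2$ and $n\ge3$ with the following property. Put $R=\Z[z_1^{\pm1},\dots,z_d^{\pm1}]$. From $f$ one can compute generators of a nonzero ideal $I\subseteq R$, and a matrix $g\in M_n(R)$ which is invertible modulo $I$, such that:
\begin{itemize}
\item[(i)] if $f$ is solvable, then $g$ is congruent modulo $I$ to an element of $\operatorname{EL}_n(R)$;
\item[(ii)] if $f$ is not solvable, then $g$ is not congruent modulo $I_\Q$ to any element of $\operatorname{GL}_n(R_\Q)$.
\end{itemize}
\end{prop}

\noindent We first restate solvability in terms of quadrics through a finite set. Let $\mu$ run through the nonconstant monomials in $\xi$ of degree at most $\delta$, and define a polynomial map $\Phi:\R^{1+l}\to\R^k$ by
\[
\Phi(\eta,\xi)=\big(2\eta^2,\ 2\eta f(\xi),\ 2\eta^2f(\xi),\ (\mu(\xi))_\mu\big).
\]
Let $a^1,\dots,a^s\in\Z^k$ be its values on the grid $\{0,\dots,2\delta+4\}^{1+l}$, listed with repetitions. Note that $k$ and $s$ do not depend on $f$, and that every $a^\alpha$ has even first coordinate.

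For $\nu\in\Z^k$ put $\widehat\nu=(1,\nu)$. We say that $\nu$ is {\em odd} if $\nu_1$ is odd. We say that $\nu$ is {\em dependent} if every rational polynomial of degree at most two which vanishes at all the $a^\alpha$ also vanishes at $\nu$. Equivalently,
\begin{equation}\label{dependent}
\widehat\nu\otimes\widehat\nu=\sum_\alpha c_\alpha\,\widehat a^\alpha\otimes\widehat a^\alpha
\end{equation}
for some $c_\alpha\in\Q$. Let $m$ be $30$ times the index of the integer span of the $\widehat a^\alpha\otimes\widehat a^\alpha$ in the group of integer points of their rational span. Then the $c_\alpha$ can always be taken in $\Z[1/m]$.

\begin{lem}\label{odd}
The polynomial $f$ is solvable if and only if there is an odd dependent point.
\end{lem}

\begin{proof}
Suppose that $q$ has degree at most two and vanishes at the $a^\alpha$. Then $q\circ\Phi$ has degree at most $2\delta+4$ and vanishes on the grid, so it is zero. Hence if $f(\xi)=0$ with $\xi\in\Z^l$, the point $\Phi(1/\sqrt2,\xi)=(1,0,0,(\mu(\xi))_\mu)$ is odd and dependent.

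Conversely let $\nu$ be odd and dependent. It satisfies the quadratic relations $\nu_{\mu\mu'}=\nu_\mu\nu_{\mu'}$, so there is $\xi\in\Z^l$ with $\nu_\mu=\mu(\xi)$ for all $\mu$. Since $f(\xi)$ is an affine function of the $\nu_\mu$, the relations $\nu_3=\nu_1f(\xi)$ and $\nu_2^2=2\nu_3f(\xi)$ are also quadratic, and so they hold. Thus $\nu_2^2=2\nu_1f(\xi)^2$. As $\nu_1$ is odd, counting powers of $2$ gives $f(\xi)=0$.
\end{proof}

\noindent Next we pass to a differential equation. Put
\[
S=\Z[1/m][x_1^{\pm1},\dots,x_k^{\pm1},y],\qquad\mathfrak p=(y-x_1^2+1,\ x_2-1,\dots,x_k-1).
\]
The curve defined by $\mathfrak p$ meets the hyperplane $y=0$ at the two points $o_\pm$ with $x=(\pm1,1,\dots,1)$. Let $\Omega$ be the module of differentials of $S$, which is free on $dx_1,\dots,dx_k,dy$. Define
\[
\mathcal N=\Big\{u\in S^s:\ \sum_\alpha u_\alpha x^{a^\alpha}\,\widehat a^\alpha\in yS^{k+1}\ \text{ and }\ \sum_\alpha u_\alpha\in\mathfrak p\Big\}.
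\]
Let $\mathcal N\Omega\subseteq\Omega^s$ consist of the vectors of forms in which the coefficient vectors of $dx_1,\dots,dx_k,dy$ all lie in $\mathcal N$. Finally put
\[
\mathcal H=\Omega^s/\big(d(S^s)+\mathcal N\Omega\big),\qquad\omega=(y^2dx_1,0,\dots,0).
\]
The quotient $\mathcal H$ is only an abelian group.

\begin{lem}\label{pde}
If $f$ is solvable then $\omega=0$ in $\mathcal H$. If $f$ is not solvable then $\omega\ne0$ in $\mathcal H_\Q$.
\end{lem}

\begin{proof}
Write $\vartheta_j=x_j\,\partial/\partial x_j$ and $\rho=x_1^5/5-2x_1^3/3+x_1$. Then $d\rho=(x_1^2-1)^2dx_1$ and $\rho(\pm1)=\pm8/15$.

Suppose that $f$ is solvable. Choose an odd $\nu$ and $c_\alpha\in\Z[1/m]$ satisfying (\ref{dependent}), so that $\sum_\alpha c_\alpha q(a^\alpha)=q(\nu)$ whenever $\deg q\le2$. Put $u_\alpha=\frac8{15}c_\alpha x^{\nu-a^\alpha}$. For each $j$,
\begin{equation}\label{first}
\sum_\alpha(\vartheta_ju_\alpha)\,x^{a^\alpha}\,\widehat a^\alpha=\tfrac8{15}\,x^\nu\sum_\alpha c_\alpha(\nu_j-a^\alpha_j)\,\widehat a^\alpha=0 .
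\end{equation}
Each $x^{\nu-a^\alpha}$ takes the value $\pm1$ at $o_\pm$. So in the same way the function $h=\sum_\alpha u_\alpha-\rho$ vanishes at $o_\pm$, as do all $\vartheta_jh$ and $\vartheta_i\vartheta_jh$. The ideals of the two points in $\Z[1/m][x_1^{\pm1},\dots,x_k^{\pm1}]$ are comaximal, and therefore
\[
h\in(x_1^2-1,x_2-1,\dots,x_k-1)^3\subseteq(yS+\mathfrak p)^3\subseteq y^2S+\mathfrak p^2 .
\]
Write $h=y^2h_1+h_2$ with $h_2\in\mathfrak p^2$, and put $u'=u-(y^2h_1,0,\dots,0)$. By (\ref{first}), the coefficient vectors of $du'-\omega$ satisfy the first condition in the definition of $\mathcal N$. They satisfy the second because the sum of the components of $du'-\omega$ is
\[
\big((x_1^2-1)^2-y^2\big)dx_1+dh_2\in\mathfrak p\,\Omega .
\]
Hence $\omega=0$ in $\mathcal H$.

Now suppose that $du-\omega\in(\mathcal N\Omega)_\Q$ for some $u\in S_\Q^s$. Expand $u_\alpha|_{y=0}=\sum_\nu u_{\alpha\nu}x^{\nu-a^\alpha}$, and put $\gamma_\nu=\sum_\alpha u_{\alpha\nu}$. The first condition gives $\sum_\alpha u_{\alpha\nu}(\nu_j-a^\alpha_j)\widehat a^\alpha=0$ for all $\nu$ and $j$, that is,
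\[
\sum_\alpha u_{\alpha\nu}\,\widehat a^\alpha\otimes\widehat a^\alpha=\Big(\sum_\alpha u_{\alpha\nu}\widehat a^\alpha\Big)\otimes\widehat\nu .
\]
The left side is symmetric, so the right side equals $\gamma_\nu\,\widehat\nu\otimes\widehat\nu$. Thus $\nu$ is dependent whenever $\gamma_\nu\ne0$. The second condition shows that the image of $\sum_\alpha u_\alpha$ in $(S/\mathfrak p)_\Q=\Q[x_1^{\pm1}]$ differs from $\rho$ by a constant. Subtracting its values at $o_+$ and $o_-$ gives $2\sum_{\nu\text{ odd}}\gamma_\nu=16/15$. So there is an odd dependent point, and $f$ is solvable by Lemma \ref{odd}.
\end{proof}

\noindent We shall use the following results about commutative rings. All $K$-groups are written additively.
\begin{itemize}
\item[1.] (\cite{ms}; see \cite[Theorem III.5.11.1]{weibel}.) If $T=S\oplus\mathfrak n$ with $S$ a subring and $\mathfrak n$ a nilpotent ideal, then $K_2(T)=K_2(S)\oplus K_2(T,\mathfrak n)$. The group $K_2(T,\mathfrak n)$ is presented by the Dennis-Stein symbols $\langle a,b\rangle$, with $a$ or $b$ in $\mathfrak n$, subject to
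\begin{gather*}
\langle a,b\rangle=-\langle b,a\rangle,\qquad\langle a,b\rangle+\langle a,c\rangle=\langle a,b+c-abc\rangle,\\
\langle a,bc\rangle=\langle ab,c\rangle+\langle ac,b\rangle .
\end{gather*}
Each symbol is an explicit word in the Steinberg generators $x_{12}(\cdot)$ and $x_{21}(\cdot)$.
\item[2.] (\cite[Theorem 6.4]{milnor}.) If $\Lambda\to T$ is surjective, there is a homomorphism $K_2(T)\to K_1(\Lambda\times_T\Lambda)$ whose kernel is the image of $K_2(\Lambda)$. It sends a Steinberg word to the class of $(e,1)$, where $e$ is the product of elementary matrices obtained by lifting the entries of the word to $\Lambda$.
\item[3.] (See \cite[Chapters III and V]{weibel}.) A polynomial ring over $\Q$ has the same $K_2$ as $\Q$. For a Laurent polynomial ring over $\Q$, the determinant is injective on $K_1$.
\item[4.] (\cite{vas}.) If $C$ is Noetherian and $n\ge\dim C+3$, then every matrix in $\operatorname{GL}_n(C)$ with zero class in $K_1(C)$ lies in $\operatorname{EL}_n(C)$.
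\end{itemize}

\noindent Let $T_0$ be the quotient of $\Z[v_\alpha,w_\alpha:1\le\alpha\le s]$ by the ideal generated by the elements $v_\alpha^4-v_\alpha w_\alpha^2$ and $w_\alpha^4-v_\alpha^2w_\alpha$, together with all monomials of degree six. In $T_0$ the element
\[
\varepsilon_\alpha:=v_\alpha^5=v_\alpha^2w_\alpha^2=w_\alpha^5
\]
is annihilated by every variable. Let $\lambda_\alpha$ send a polynomial to the sum of its coefficients at these three monomials. The only monomial multiples of the generators of the ideal which involve them are $v_\alpha(v_\alpha^4-v_\alpha w_\alpha^2)$ and $w_\alpha(w_\alpha^4-v_\alpha^2w_\alpha)$. So $\lambda=(\lambda_\alpha)$ is a well-defined additive map $T_0\to\Z^s$, and it sends the $\varepsilon_\alpha$ to the standard basis.

For $u\in S^s$ write $u\cdot\varepsilon=\sum_\alpha u_\alpha\varepsilon_\alpha$. Then $\mathcal N\cdot\varepsilon$ is an ideal of $S\otimes T_0$, and we put
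\[
T=(S\otimes T_0)/(\mathcal N\cdot\varepsilon)=S\oplus\mathfrak n,\qquad\zeta=\langle y^2\varepsilon_1,x_1\rangle\in K_2(T,\mathfrak n),
\]
where $\mathfrak n$ is the nilpotent ideal generated by the $v_\alpha$ and $w_\alpha$.

\begin{lem}\label{symbol}
If $f$ is solvable then $\zeta=0$. If $f$ is not solvable then $\zeta$ has infinite order in $K_2(T_\Q,\mathfrak n_\Q)$.
\end{lem}

\begin{proof}
Let $W$ be the ideal of $T$ generated by the $\varepsilon_\alpha$, so that $W\mathfrak n=0$ and $W\subseteq\mathfrak n^2$. Let $a\in W$. The second relation shows that $\langle a,\cdot\rangle$ is additive on $\mathfrak n$, and the third that it vanishes on $\mathfrak n^2$. For $b,c\in S$ we therefore have
\[
\langle a,b\rangle+\langle a,c\rangle=\langle a,b+c-abc\rangle=\langle a,b+c\rangle+\langle a,-abc\rangle=\langle a,b+c\rangle .
\]
The symbol $\langle a,b\rangle$ is also additive in $a\in W$. So by the third relation, $a\otimes db\mapsto\langle a,b\rangle$ defines a homomorphism $W\otimes_S\Omega\to K_2(T,\mathfrak n)$. Composing it with the map induced by $u\mapsto u\cdot\varepsilon$ gives a homomorphism $\Omega^s\to K_2(T,\mathfrak n)$ which kills $\mathcal N\Omega$ and sends $\omega$ to $\zeta$.

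We claim that it also kills $d(S^s)$, that is, $\langle b,\varepsilon_\alpha\rangle=0$ for $b\in S$. Put $\zeta_1=\langle bv_\alpha^4,v_\alpha\rangle$ and $\zeta_2=\langle bw_\alpha^4,w_\alpha\rangle$. Applying the third relation to the three expressions for $\varepsilon_\alpha$, and using the relations of $T_0$, we find
\[
\langle b,\varepsilon_\alpha\rangle=5\zeta_1=2\zeta_1+2\zeta_2=5\zeta_2 .
\]
Hence $5\langle b,\varepsilon_\alpha\rangle=4\langle b,\varepsilon_\alpha\rangle$, which proves the claim. The first assertion now follows from Lemma \ref{pde}.

For the second, let $\partial=d\otimes1:S_\Q\otimes T_0\to\Omega_\Q\otimes T_0$. For $a,b\in S_\Q\otimes T_0$ let $\chi(a,b)$ be the class of $(1\otimes\lambda)(a\,\partial b)$ in $\mathcal H_\Q$. Then $\chi$ is bilinear, $\chi(a,bc)=\chi(ab,c)+\chi(ac,b)$, and $\chi(1,b)=0$. In particular $\chi$ is antisymmetric. If $u\in\mathcal N_\Q$ and $b_0\in S_\Q$ is the constant term of $b$, then $\chi(u\cdot\varepsilon,b)$ is the class of $u\,db_0$, which is zero. So $\chi$ descends to $T_\Q$, and $a\,db\mapsto\chi(a,b)$ is a linear map from $\Omega^1_{T_\Q}/dT_\Q$ to $\mathcal H_\Q$.

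When $a$ or $b$ lies in $\mathfrak n_\Q$, consider the finite sum
\[
\ell(a,b)=\sum_{j\ge1}\frac{a^jb^{j-1}}{j}\,db,
\]
which is formally $-\log(1-ab)\,db/b$. We have
\begin{gather*}
\ell(a,b)+\ell(b,a)=d\sum_{j\ge1}\frac{(ab)^j}{j^2},\qquad\ell(b,a)+\ell(c,a)=\ell(b+c-abc,a),\\
\ell(a,bc)=\ell(ab,c)+\ell(ac,b),
\end{gather*}
the second identity coming from $(1-ab)(1-ac)=1-a(b+c-abc)$. Hence $\ell$ defines a homomorphism $K_2(T_\Q,\mathfrak n_\Q)\to\Omega^1_{T_\Q}/dT_\Q$. The resulting map into the rational vector space $\mathcal H_\Q$ sends $\zeta$ to $\omega$, and Lemma \ref{pde} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{algebra}]
Let $\Lambda$ be the polynomial ring over $\Z$ which maps onto $T$ with one variable for each of $1/m$, $x_j$, $x_j^{-1}$, $y$, $v_\alpha$, $w_\alpha$. Let $\mathfrak a$ be the kernel and put $C_0=\Lambda\times_T\Lambda$. Lifting the word for $\zeta$ as in fact 2 gives $g_0=(e,1)\in\operatorname{SL}_2(C_0)$. If $f$ is solvable then $g_0$ has zero class in $K_1(C_0)$. By fact 3 the image of $K_2(\Lambda_\Q)$ in $K_2(T_\Q)$ lies in the summand $K_2(S_\Q)$. So if $f$ is not solvable, then $g_0$ has infinite order in $K_1((C_0)_\Q)$, by Lemma \ref{symbol} and fact 2.

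The ring $C_0$ is generated by the diagonal copies of the variables and the elements $(a,0)$, where $a$ runs through generators of $\mathfrak a$. Syzygies, membership and kernels of ring homomorphisms are computable for finitely generated rings (see \cite[Chapter 4]{al}). So we can compute generators of $\mathcal N$, and then a presentation $C_0=\Z[X_1,\dots,X_d]/I_0$.

To make $d$ independent of $f$ it suffices to bound the number of generators of $\mathcal N$, since a generating set of a given size can be found by search. The module defined by the first condition alone is generated by $yS^s$ and the vectors $(x^{-a^\alpha}c_\alpha)_\alpha$, where $c$ runs through a basis of the integer relations among the $\widehat a^\alpha$. It therefore has $2s$ generators, and $\mathcal N$ is a quotient of the kernel of a map $S^{2s}\to S/\mathfrak p$. Modulo $\mathfrak pS^{2s}$ this kernel is a second syzygy over the regular two-dimensional ring $S/\mathfrak p$. So it is projective, and has $2s+2$ generators by Forster's bound \cite{forster}. Hence $\mathcal N$ has $2sk+2s+2$ generators. We pad the generators of $C_0$ with at least one zero, so that $d$ is fixed and $I_0\ne0$.

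Embed $\Z[X_1,\dots,X_d]$ in $R$ by $X_j=z_j+z_j^{-1}$, and put $I=I_0R$ and $C=R/I$. Then $C$ is free of rank $2^d$ over $C_0$. Let $n=d+4$, and let $g\in M_n(R)$ be a lift of $g_0\oplus1\in\operatorname{SL}_n(C)$. Part (i) follows from fact 4, since $\dim C\le d+1$ and elementary matrices lift.

Suppose that $f$ is not solvable. Extension followed by restriction of scalars is multiplication by $2^d$ on $K_1((C_0)_\Q)$, so $g$ has nonzero class in $K_1(C_\Q)$. By fact 3, a matrix coming from $\operatorname{GL}_n(R_\Q)$ has the same class in $K_1(C_\Q)$ as its determinant. Since $\det g=1$ in $C$, part (ii) follows.
\end{proof}

\section{Undecidability Theorem}\label{UT}

\noindent Let $G_0$ be the free abelian group on $z_1,\dots,z_d$, so that $R=\Z G_0$, and let $G=\langle t\rangle\times G_0$. Given $f$, take $I=(q_1,\dots,q_r)$ and $g$ from Proposition \ref{algebra}. Put $N=(2r+1)n$, and write elements of $R^N$ as $(u,v,w)\in R^{rn}\oplus R^{rn}\oplus R^n$. Let $F$ be the $rn\times n$ matrix with blocks $q_11_n,\dots,q_r1_n$. Define an $N\times N$ matrix $b$ and an $n\times N$ matrix $D_g$ by
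\[
(u,v,w)\,b=(0,u,vF),\qquad e\,D_g=(0,0,eg).
\]
Define $D_1$ in the same way, with the identity matrix in place of $g$.

We now make these matrices nonnegative. Let $p\in\Z G$, and let $Q$ be an $i\times j$ matrix over $\Z G$ with $i,j\in\{n,N\}$. Writing $J$ for the $2i\times2j$ matrix of ones, put
\[
[p,Q]=\frac p{2j}\,J+\frac12\begin{pmatrix}Q&-Q\\-Q&Q\end{pmatrix}.
\]
This expression is additive in $(p,Q)$, its rows sum to $p$, and
\[
[p,Q]\,[p',Q']=[pp',QQ'].
\]
For $q\in\Z G$ let $|q|$ be obtained by taking absolute values of the coefficients. Then $[p,Q]$ is a matrix over $\Z_+G$ provided that
\begin{equation}\label{dom}
p\in2N\Z G,\quad\text{and}\quad q\in2\Z G,\ \ p\ge N|q|\ \text{ for every entry $q$ of $Q$}.
\end{equation}

Let $\Sigma$ consist of the identity matrix and the elementary $n\times n$ matrices whose off-diagonal entry is $\pm1$ or $\pm z_j^{\pm1}$. This finite set is closed under inverses, and it generates $\operatorname{EL}_n(R)$ because $n\ge3$. Choose $\theta\in R$ with $\theta\ge2+2\sum_j(z_j+z_j^{-1})$, and with $\theta\ge|q|$ for every entry $q$ of $4(1+b)$, $4D_1$, $4D_g$ and the matrices $2U$, $U\in\Sigma$. Put $\kappa=2N\theta$. For any fixed $q\in R$ we then have
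\begin{equation}\label{room}
\kappa^j\ge2^j|q|\quad\text{for all sufficiently large }j .
\end{equation}

For $j\ge0$ and an $n\times N$ matrix $D$ over $R$, define
\[
M_j(D)=\begin{pmatrix}[\kappa^2t,\,4t]&[\kappa^{j+2}t,\,2^{j+2}tD]\\[2pt] [\kappa^{j+2}t^{j+1},\,0]&[\kappa_j,\,4t(1+b)]\end{pmatrix},\qquad\kappa_j=\sum_{i=1}^{j+1}(\kappa^2t)^i .
\]
The two matrices associated to $f$ are
\[
A=M_0(D_1)\qquad\text{and}\qquad B=M_0(D_g).
\]
They are computable from $f$ and have degree one. All their entries are nonzero elements of $\Z_+G$, and every row of each sums to $2\kappa^2t$.

\begin{lem}\label{yes}
If $f$ is solvable then $A$ and $B$ are unitally related.
\end{lem}

\begin{proof}
Write $g=V+hF$ with $V\in\operatorname{EL}_n(R)$ and $h$ an $n\times rn$ matrix over $R$. With $H=(0,h,0)$ this says that
\[
D_g=VD_1+Hb .
\]

We first deal with $V$. Suppose that $M_j(D)$ is a matrix over $\Z_+G$, and let $U\in\Sigma$. The move of Examples \ref{moves} (ii) replaces its second block row by $\big([\kappa^{j+4}t^{j+2},0],\ [\kappa_{j+1},4t(1+b)]\big)$. The resulting matrix is the product
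\[
\begin{pmatrix}[\kappa t,\,2tU^{-1}]&[\kappa^{j+2}t,\,2^{j+2}tD]\\[2pt] [\kappa^{j+3}t^{j+2},\,0]&[\kappa_{j+1},\,4t(1+b)]\end{pmatrix}
\begin{pmatrix}[\kappa,2U]&0\\0&1\end{pmatrix},
\]
and by (\ref{dom}) both factors are matrices over $\Z_+G$. Their product in the opposite order is $M_{j+1}(UD)$. Hence $M_j(D)$ is related to $M_{j+1}(UD)$. Since $\Sigma$ generates $\operatorname{EL}_n(R)$ and contains the identity, for all large $j$ we obtain chains of $j$ such steps from $A$ to $M_j(VD_1)$ and from $B$ to $M_j(D_g)$.

Now let $(D,K)$ be either $(VD_1,H)$ or $(D_g,0)$, and put
\[
L=\begin{pmatrix}1&[\kappa^{j-1},2^jK]\\0&1\end{pmatrix}.
\]
The first block column of $M_j(D)L^{-1}$ is that of $M_j(D)$, and the second consists of
\[
\big[(\kappa-1)\kappa^{j+1}t,\ 2^{j+2}t(D-K)\big]\quad\text{and}\quad\big[\kappa_j-\kappa^{2j+1}t^{j+1},\ 4t(1+b)\big].
\]
We have $\kappa-1\ge1$, and $\kappa_j-\kappa^{2j+1}t^{j+1}\ge\kappa^2t$ when $j\ge1$. So by (\ref{dom}) and (\ref{room}), both $L$ and $M_j(D)L^{-1}$ are matrices over $\Z_+G$ with no zero rows once $j$ is large. By Examples \ref{moves} (i), $M_j(D)$ is then related to $LM_j(D)L^{-1}$.

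Each block of $LM_j(D)L^{-1}$ has the form $[p,Q]$. The four elements $p$ do not depend on $(D,K)$, and the four matrices $Q$ make up
\[
\begin{pmatrix}4t&2^{j+2}t(D+Kb)\\0&4t(1+b)\end{pmatrix}.
\]
Since $D+Kb=D_g$ in both cases, the chains from $A$ and $B$ end at the same matrix.

It remains to follow the units. A row vector which is constant on each of the two blocks stays so when multiplied by a matrix with blocks $[p,Q]$, and the result does not depend on the matrices $Q$. By Examples \ref{moves}, the two chains act on the all-ones vector by such multiplications, with the same elements $p$ at each stage. So the two units have the same image.
\end{proof}

\begin{lem}\label{no}
If $\cok(1-A)_\Q$ and $\cok(1-B)_\Q$ are isomorphic $\Q G$-modules then $f$ is solvable.
\end{lem}

\begin{proof}
The space $\Q^{2i}$ is the direct sum of the constant vectors, the vectors $(v,-v)$, and the vectors $(v,v)$ with coordinate sum zero. On these three summands $[p,Q]$ acts as $p$, $Q$ and $0$, if we use the constant vector with sum one as basis for the first. Hence $B$ is similar over $\Q$ to
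\[
\kappa^2t\begin{pmatrix}1&1\\1&1\end{pmatrix}\ \oplus\ 4t(1+\Delta)\ \oplus\ 0,\qquad\text{where }\Delta=\begin{pmatrix}0&D_g\\0&b\end{pmatrix}.
\]
Since $\Delta^3=0$, it follows that $\cok(1-B)_\Q=R_\Q[\kappa^{-1}]\oplus M$, where $M=R_\Q^{n+N}$. Here $t^{-1}$ acts as $2\kappa^2$ on the first summand and as $4(1+\Delta)$ on the second. The first summand is a domain in which $2\kappa^2\ne4$, so $M$ is the kernel of $(t^{-1}-4)^3$. Thus $\cok(1-B)_\Q$ determines the $R_\Q$-module $M$ together with its endomorphism
\[
\Delta:(e,u,v,w)\mapsto(0,0,u,\,vF+eg).
\]

The submodule $M\Delta^2$ consists of the vectors $(0,0,0,w)$ with all entries of $w$ in $I_\Q$. As $I\ne0$, the elements of $M$ having a multiple in $M\Delta^2$ by a nonzero scalar form the submodule $M'=\{(0,0,0,w)\}\cong R_\Q^n$. Its preimage under $\Delta$ is $M''=\{(e,0,v,w)\}$. As $g$ is invertible modulo $I$, we have $M\Delta=\{(0,0,v,w)\}$, and so $M''/M\Delta\cong R_\Q^n$. The map
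\[
M''/M\Delta\longrightarrow M'/M\Delta^2
\]
induced by $\Delta$ is $e\mapsto eg$ modulo $I_\Q$.

The same description applies to $A$, with $g$ replaced by $1$. An isomorphism from $\cok(1-B)_\Q$ to $\cok(1-A)_\Q$ therefore induces matrices $U,V\in\operatorname{GL}_n(R_\Q)$, on $M''/M\Delta$ and $M'$ respectively, with $gV\equiv U$ modulo $I_\Q$. By Proposition \ref{algebra} (ii), $f$ is solvable.
\end{proof}

\begin{thm}\label{main}
For the matrices $A$ and $B$ associated to $f$, the following are equivalent.
\begin{itemize}
\item[(i)] The polynomial $f$ has an integer zero.
\item[(ii)] $A$ and $B$ are unitally related.
\item[(iii)] There is a weighted conjugacy $\X_A\to\X_B$.
\item[(iv)] $A$ and $B$ are strong shift equivalent over $\Z_+G$.
\item[(v)] $A$ and $B$ are shift equivalent over $\Z_+G$.
\item[(vi)] $\cok(1-A)_\Q\cong\cok(1-B)_\Q$ as $\Q G$-modules.
\end{itemize}
Consequently, for the fixed group $G\cong\Z^{d+1}$, each of the relations (ii)--(vi) is undecidable for matrices over $\Z_+G$ with no zero entries.
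\end{thm}

\begin{proof}
Lemma \ref{yes}, Lemma \ref{relconj} and Theorem \ref{classical} (ii) give (i)$\Rightarrow$(ii)$\Rightarrow$(iii)$\Rightarrow$(iv). Multiplying together the factors in a strong shift equivalence gives a shift equivalence. In a shift equivalence, $P$ and $Q$ induce mutually inverse maps on the cokernels, because $A$ and $B$ act there as the identity. So (iv)$\Rightarrow$(v)$\Rightarrow$(vi). Finally (vi)$\Rightarrow$(i) is Lemma \ref{no}.
\end{proof}

\section{Applications}\label{App}

\noindent We now turn the weights of $A$ and $B$ into integers. Let $p_0,\dots,p_d$ be distinct primes, and identify $G$ with the subgroup of $\Q_{>0}$ which they generate by setting
\[
z_j=p_j,\qquad t=p_0(p_1\cdots p_d)^h .
\]
Here $h$ is chosen so large that, in every weight of $A$ or $B$, the exponent of each of $p_1,\dots,p_d$ exceeds the number of edges of either graph. The exponent of $p_0$ in each weight is one.

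\subsection{Conjugacy of Markov Chains}\label{MC}

\begin{thm}\label{markov}
No algorithm decides whether two finite mixing Markov chains with rational transition probabilities are conjugate.
\end{thm}

\begin{proof}
The weights of the edges leaving any vertex of $E_A$ or $E_B$ add up to the same integer $\lambda$, namely the value of $2\kappa^2t$. So $c_A/\lambda$ and $c_B/\lambda$ define mixing Markov chains with rational probabilities. Call their laws $\mu_A$ and $\mu_B$. By Theorem \ref{main} it suffices to show that a conjugacy $\phi:\X_A\to\X_B$ carries $\mu_A$ to $\mu_B$ if and only if it is weighted.

If $\phi$ is weighted then $\log(c_B\circ\phi)$ and $\log c_A$ are cohomologous. They therefore have the same equilibrium state, and $\phi$ carries $\mu_A$ to $\mu_B$.

Conversely, let $x$ lie on a periodic orbit of length $q$ and weight $w$. The cylinder determined by $x_{-jq}\cdots x_{jq-1}$ has measure equal to a positive constant times $(w/\lambda^q)^{2j}$. Its image under $\phi$ lies between two such cylinders around $\phi x$, whose indices differ from $j$ by a bounded amount. So if $\phi$ preserves the measures then it preserves $w$, and it is weighted by Theorem \ref{classical} (i).
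\end{proof}

\begin{rmk}
The decomposition in the proof of Lemma \ref{no} shows that
\[
\det(1-A)=\det(1-B)=(1-2\kappa^2t)(1-4t)^{n+N}
\]
for every $f$. So Theorem \ref{markov} holds even for pairs of chains with the same stochastic zeta function.
\end{rmk}

\subsection{Conjugacy and Flow Equivalence of Labelled Graphs}\label{LG}

The next lemma is a standard consequence of Liv\v{s}ic's theorem.

\begin{lem}\label{lengths}
Let $\phi$ be a flow equivalence between irreducible edge shifts $X$ and $X'$ which preserves the lengths of closed orbits. Then there is a conjugacy $X\to X'$ inducing the same bijection of orbits.
\end{lem}

\begin{proof}
Let $\tau$ and $\tau'$ be the projections of the suspensions onto $\R/\Z$. Since $X$ is totally disconnected, $\tau'\phi-\tau$ lifts to a continuous real function $u$ on $X\times[0,1]$. The integer-valued function $u(x,1)-u(\sigma x,0)$ sums to zero over every periodic orbit. By Theorem \ref{classical} (i) we can alter $u$ by an integer-valued function so that it descends to the suspension.

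Let $\psi(y)$ be the result of flowing $\phi(y)$ for time $-u(y)$. Then $\psi$ is continuous, maps orbits into orbits, and satisfies $\tau'\psi=\tau$. So it commutes with the flows and maps $X$ into $X'$. It induces the same bijection of orbits as $\phi$, and it is bijective on each orbit because lengths are preserved.
\end{proof}

\begin{thm}\label{labelled}
Conjugacy and flow equivalence are both undecidable for finite labelled graphs with primitive underlying graph.
\end{thm}

\begin{proof}
Form a labelled graph $(F_A,\pi_A)$ by replacing each edge $e$ of $E_A$ with $c_A(e)$ parallel edges, all labelled $e$. It presents $\X_A$. Define $(F_B,\pi_B)$ likewise. We show that these labelled graphs are conjugate if $f$ is solvable, and that $f$ is solvable if they are flow equivalent.

Let $\nu_j:G\to\Z$ give the exponent of $p_j$. An edge over $e$ can be encoded by $\nu_j(c_A(e))$ digits in base $p_j$, for each $j=0,\dots,d$. All these exponents are positive. So concatenating the digits along a path identifies $\X_{F_A}$ with $\X_A\times\prod_j\{0,\dots,p_j-1\}^{\Z}$, where the first digit of the zeroth edge is given index zero. The label map becomes the projection onto $\X_A$, and the shift becomes
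\[
\big(x,(\eta_j)_j\big)\mapsto\big(\sigma x,(\sigma^{\nu_j(c_A(x))}\eta_j)_j\big).
\]
If $f$ is solvable, take $\phi$ and $\beta$ satisfying (\ref{cohom}). Then
\[
\psi\big(x,(\eta_j)_j\big)=\big(\phi x,(\sigma^{\nu_j(\beta(x))}\eta_j)_j\big)
\]
defines a conjugacy $\X_{F_A}\to\X_{F_B}$ with $\pi_B\psi=\phi\pi_A$.

Now suppose that $(\psi,\phi)$ is a flow equivalence of the labelled graphs. The weight of a closed orbit in the suspension of $\X_A$ equals the number of closed orbits which $\pi_A$ maps homeomorphically onto it. Hence $\phi$ preserves weights. It also preserves lengths, since the length of an orbit is the exponent of $p_0$ in its weight. By Lemma \ref{lengths} and Theorem \ref{classical} (i) there is a weighted conjugacy, so $f$ is solvable by Theorem \ref{main}.
\end{proof}

\subsection{Gauge Actions}\label{GA}

For any matrix $M$ over $\Z_+G$ with no zero rows, the torus $\widehat G$ acts on the graph algebra $C^*(E_M)$ by $\gamma_\chi(s_e)=\chi(c_M(e))s_e$. Such actions are called {\em quasi-free}. The crossed product is the algebra of the skew product graph \cite{kp}. So Julg's theorem \cite{julg} and the formula for the $K$-theory of a graph algebra \cite{rs} identify the equivariant group $K_0^{\widehat G}(C^*(E_M))$ with the $\Z G$-module $\cok(1-M)$, the vertex projections corresponding to the generators. The first part of the following lemma is an equivariant form of results in \cite{bates,cg}.

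\begin{lem}\label{morita}
Related matrices $M$ and $M'$ have equivariantly Morita equivalent graph algebras. If they are unitally related and $M'$ has degree one, then the algebras are equivariantly isomorphic.
\end{lem}

\begin{proof}
Let $M'$ be a contraction of $M$. Each edge of $E_{M'}$ is a path $\mu$ in $E_M$ of length one or two. The elements $s_\mu$, with the projections of the surviving vertices, form a Cuntz-Krieger family, and so define an equivariant homomorphism $C^*(E_{M'})\to C^*(E_M)$. It is injective by the gauge-invariant uniqueness theorem, applied to the circle action which fixes $s_e$ when $s(e)$ is deleted and multiplies the other $s_e$ by $z$.

The Cuntz-Krieger relations at the deleted vertices show that the range is the corner defined by the surviving vertices, and that this corner is full. The induced map on equivariant $K$-theory is inverse to the isomorphism attached to the contraction. Composing these equivalences proves the first assertion.

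In the unital case we obtain an equivariant imprimitivity bimodule $\mathcal X$ from $C^*(E_M)$ to $C^*(E_{M'})$ whose class in $K_0^{\widehat G}(C^*(E_{M'}))$ is that of the identity. Since $M'$ has degree one, its skew product graph has no cycles. So the crossed product is AF and has cancellation. By Julg's correspondence, $\mathcal X$ is equivariantly isomorphic to the Hilbert module $C^*(E_{M'})$. Passing to compact operators gives the required isomorphism.
\end{proof}

\begin{thm}\label{actions}
Equivariant isomorphism and equivariant Morita equivalence are both undecidable for quasi-free actions of $\T^{d+1}$ on simple Cuntz-Krieger algebras. Equivariant isomorphism is also undecidable for the actions of $\R$ given by $\alpha_\tau(s_e)=c(e)^{i\tau}s_e$, where the $c(e)$ are positive integers.
\end{thm}

\begin{proof}
The algebras $C^*(E_A)$ and $C^*(E_B)$ are simple. If $f$ is solvable, they are equivariantly isomorphic by Lemmas \ref{yes} and \ref{morita}. If they are equivariantly Morita equivalent, then $\cok(1-A)\cong\cok(1-B)$, and $f$ is solvable by Lemma \ref{no}. The characters $w\mapsto w^{i\tau}$ are dense in $\widehat G$, so an isomorphism intertwines the actions of $\R$ if and only if it intertwines those of $\widehat G$.
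\end{proof}

\begin{cor}\label{sofic}
There is a finite alphabet $\mathcal A$ such that no algorithm decides, for infinite irreducible shifts of finite type $Y,Y'\subseteq\mathcal A^{\Z}$, whether the simple algebras $C^*(Y)$ and $C^*(Y')$ are Morita equivalent equivariantly for the full gauge actions.
\end{cor}

\begin{proof}
Take $\mathcal A=\{p_0,\dots,p_d\}$, so that $\widehat G=\T^{\mathcal A}$. Number the edges of $E_A$. Replace the $i$th edge $e$ by a path whose label begins with $p_0p_1^ip_2$ and whose letters have product $c_A(e)$. This is possible by the choice of $h$. The resulting labelled graph, weighted by its labels, returns to $E_A$ under contractions.

The letter $p_0$ marks the start of each new path, and distinct paths have distinct labels. So the label map is a conjugacy onto an irreducible shift of finite type $Y_A$. The label map of the minimal left-resolving presentation of $Y_A$ is also a conjugacy, by \cite[Theorem 3.4.17]{lm}. The two presentations are therefore conjugate by a map which preserves labels, and so are related by Theorem \ref{classical} (ii) and Examples \ref{moves} (i).

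By (\ref{bpiso}) and Lemma \ref{morita}, $C^*(Y_A)$ is equivariantly Morita equivalent to $C^*(E_A)$. The same holds for $B$, and the result follows from the proof of Theorem \ref{actions}.
\end{proof}

\noindent Our construction needs a weight group of large rank, and we do not know the least rank for which the relations in Theorem \ref{main} are undecidable. The labelled graphs in Theorem \ref{labelled} are not left-resolving. In particular, our results do not settle the conjugacy problem for shifts of finite type or sofic shifts without weights.

\end{document}
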